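\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\nn}{\mathfrak n}
\newcommand{\dd}{\mathfrak d}
\newcommand{\bb}{\mathfrak b}
\newcommand{\FF}{\mathfrak F}
\newcommand{\XX}{\mathcal X}
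\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\mult}{\mathsf m}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Plancherel mass and the number of cusp forms]
{Plancherel mass and the number of cusp forms on $\GL_n$ over a global field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a global field and $n\ge2$. For a number field, we show that the
number of cuspidal representations of $\GL_n$ over $F$ with analytic
conductor at most $Q$ is asymptotic to an explicit multiple of $Q^{n+1}$,
and we find the limiting distribution of their local components. This is the
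Weyl--Schanuel law conjectured by Brumley and Mili\'cevi\'c, who proved it
for $n\le2$ and for representations spherical at infinity. For a function
field we prove the law with a power saving. In that case we also show that
the number of cuspidal representations with any prescribed ramification,
tame or wild, is asymptotically proportional to its Plancherel mass. The
proofs use almost invariant vectors at the archimedean places, character
estimates coming from congruence cells, and Hecke operators which are close
to the identity but annihilate constant terms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a global field with ring of adeles $\A$, and let $G=\GL_n$ with
$n\ge2$. If $F$ is a number field, let $A\subset\A^\times$ be $\R_{>0}$,
embedded diagonally at the archimedean places. If $F$ is a function field,
let $A$ be generated by an idele of degree one. We regard $A$ as a central
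subgroup and put
\[
[G]=AG(F)\backslash G(\A),\qquad V=\vol([G]),
\]
where each $G(\OO_v)$ has volume one. The \emph{universal family} $\FF$ is
the set of cuspidal automorphic representations occurring in $L^2([G])$.

One expects the number of $\pi\in\FF$ with local components in given sets to
be governed by the Plancherel mass of those sets. Lapid and Shusterman
\cite{LS} recently determined how this mass is distributed at a place of
deep level. We consider the global half of the problem, which is to show
that the mass does count representations when the ramification is unbounded.

\subsection{The main result}

Let $F$ be a number field. The \emph{analytic conductor} of $\pi\in\FF$ is
$c(\pi)=\prod_vc(\pi_v)$ \cite{IS}. At a finite place $c(\pi_v)$ is the norm
of the conductor of $\pi_v$. At an archimedean place,
\[
c(\pi_v)=\prod_{j=1}^n(1+\abs{\mu_{v,j}})^{[F_v:\R]}
\quad\text{if}\quad
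L(s,\pi_v)=\prod_{j=1}^n\Gamma_{F_v}(s+\mu_{v,j}).
\]
Put $\FF(Q)=\{\pi\in\FF:c(\pi)\le Q\}$. For a finite set $S$ of places
containing the archimedean ones, let $\mu_S$ be the Plancherel measure of
$A\backslash G(F_S)$. We write $\mu_\infty$ when $S$ contains no finite place.

\begin{introtheorem}[The Weyl--Schanuel law]\label{thm:A}
For every number field $F$ and every $n\ge2$,
\[
\abs{\FF(Q)}\sim\mathscr C\,Q^{n+1}\quad(Q\to\infty),\qquad
\mathscr C=\frac{V\Res_{s=1}\zeta_F(s)}{(n+1)\,\zeta_F(n+1)^{n+1}}
\int\frac{d\mu_\infty(\pi_\infty)}{c(\pi_\infty)^{n+1}}.
\]
For every $S$, the components $\pi_S$ of the members of $\FF(Q)$
equidistribute with respect to the probability measure proportional to
$c(\pi_S)^{-n-1}d\mu_S(\pi_S)$.
\end{introtheorem}

This answers a question of Sarnak, in the form conjectured by Brumley and
Mili\'cevi\'c \cite[\S1]{BM}. Equidistribution is made precise in
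Theorem~\ref{thm:main}. It implies that the Ramanujan conjecture at any
given place holds on a subset of $\FF$ of density one.

\subsection{Function fields}

Now let $F$ be a function field of any characteristic, with constant field
$\Fq$, genus $g_F$ and class number $h_F$. Below, $\delta>0$ depends only on
$n$, and the implied constants depend only on $F$, $n$ and $A$.

\begin{introtheorem}[Counting by conductor]\label{thm:B}
The number of $\pi\in\FF$ whose conductor has degree $N$ is
\[
\frac{V\,h_F\,q^{1-g_F}}{(q-1)\,\zeta_F(n+1)^{n+1}}\,q^{(n+1)N}
+O\bigl(q^{(n+1-\delta)N}\bigr).
\]
\end{introtheorem}

We can also prescribe the ramification completely. A \emph{ramification
datum} $\Theta=(\Theta_v)$ is a choice of a connected component $\Theta_v$
of the tempered dual of $G(F_v)$ for every $v$, equal to the unramified
component for almost all $v$. Its \emph{mass} is
$\mu(\Theta)=\prod_v\mu_v(\Theta_v)$, where $\mu_v$ is the Plancherel
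measure. The central characters of the members of $\Theta_v$ have a common
restriction $\omega_v$ to $\OO_v^\times$. Call $\Theta$ \emph{coherent} if
$\prod_v\omega_v$ is trivial on $\Fq^\times$. The datum of an automorphic
representation is necessarily coherent.

\begin{introtheorem}[Prescribed ramification]\label{thm:C}
For every coherent ramification datum $\Theta$,
\[
\#\{\pi\in\FF:\pi_v\in\Theta_v\text{ for all }v\}
=(q-1)V\mu(\Theta)+O\bigl(\mu(\Theta)^{1-\delta}\bigr).
\]
In particular, up to twisting each $\Theta_v$ by a character, only finitely
many coherent data fail to come from a cuspidal representation.
\end{introtheorem}

By L.~Lafforgue's theorem \cite{Laf}, these results count irreducible
$n$-dimensional $\ell$-adic Galois representations of $F$, first by Artin
conductor and then with a prescribed restriction to every inertia group. No
auxiliary ramified place is needed. Theorem~\ref{thm:C} also shows that the
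Levi densities of \cite{LS} are frequencies of actual cusp forms
(Corollary~\ref{cor:levi}).

We obtain no error term in Theorem~\ref{thm:A}, and we prove
Theorem~\ref{thm:C} only for function fields.

\subsection{Idea of the proof}

When $\pi_\infty$ is confined to a bounded set, Theorem~\ref{thm:A} follows
from known limit multiplicity theorems by a sieve. What has to be shown is
that the remaining representations are negligible. We prove that at most
$O(\abs\qq^nX^n(\log X)^{O(1)})$ representations have level $\qq$ and
archimedean conductor at most $X$ (Theorem~\ref{thm:uniform}). Summing over
$\abs\qq\le Q/X$ gains almost a factor $X$. It is essential that nothing, not
even a logarithm, is lost in $\qq$.

Suppose that the archimedean parameters have sizes $M_1\ge\dots\ge M_n$. We
construct a vector that barely moves under the matrices whose $j$th row is
within a small multiple of $1/M_j$ of the $j$th row of the identity. This
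set has volume about $X^{-n}$ and plays the part of a congruence subgroup.
Bessel's inequality then reduces the bound to a count of lattice points. The
construction applies to every generic unitary representation, and it needs
no Paley--Wiener theorem.

Over a function field the difficulty is the continuous spectrum. The center
of a Levi subgroup acts on constant terms, and once the ramification is
prescribed it acts through very few characters. For each such character and
each pair of places of equal degree, we write down a Hecke operator of
Plancherel mean one that annihilates the corresponding part of the constant
term. Disjoint pairs give independent random variables for the Plancherel
measure, so the average over many pairs is close to the identity. Its kernel
is therefore small, and almost all automorphic forms are cuspidal
(Section~\ref{sec:mult}).

\subsection{Relation to earlier work}

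Brumley and Mili\'cevi\'c \cite{BM} proved the law, with a logarithmic
saving, for $n\le2$ and for the subfamily that is spherical at infinity.
They reduced the general case to an effective limit multiplicity hypothesis,
which we neither use nor prove. For $n\ge3$ the best upper bound we know for
the whole family is $O(Q^{2n+\varepsilon})$ \cite[Appendix]{BTZ}. For
bounded $\pi_\infty$ we rely on Finis--Lapid--M\"uller \cite{FLM} and
Finis--Lapid \cite{FL}.

The use of almost invariant vectors as archimedean newvectors is due to Jana
and Nelson \cite{JN}, and Jana \cite{Jana} applied it to harmonically
weighted counts at level one. Our Lemma~\ref{lem:vector} is weaker than
their theorem for $\GL_n(\R)$, because our set depends on all the $M_j$.
Its proof is short and includes complex places.

Exact counts of local systems, under restrictions on the rank or the
ramification, are due to Drinfeld, Deligne--Flicker and Yu; see
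\cite{Del,Yu}. Over number fields, Weinstein \cite{Wei} proved an analogue of
Theorem~\ref{thm:C} for Hilbert modular forms, and Kim, Shin and Templier
\cite{KST} treated a varying tame supercuspidal component. The idea of
annihilating Eisenstein series with Hecke operators at two places is due to
Lindenstrauss and Venkatesh \cite{LV}, who work at a fixed level. Averaging
over many pairs of places is what allows the level to grow. Our character
estimate uses Howe's congruence cells, as in \cite[\S2.9]{LS}, together with
a uniform version of the sublevel estimate of \cite[Appendix~A]{LS}.

\section{Preliminaries}

\subsection{Notation}

Implied constants may depend on $F$, $n$ and fixed auxiliary choices. For a
finite place $v$ let $\pp_v$, $\varpi_v$ and $q_v$ be the maximal ideal, a
uniformizer and the residue cardinality. Put $\Oh=\prod_{v<\infty}\OO_v$ and
$K=\prod_{v<\infty}K_v=G(\Oh)$. An \emph{ideal} means an open ideal $\nn$ of
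$\Oh$. Its norm is $\abs\nn$, its number of prime factors is $s(\nn)$, and
$K(\nn)$ is the principal congruence subgroup. For fixed $C$, both
$C^{s(\nn)}$ and the number of divisors of $\nn$ are
$O_\varepsilon(\abs\nn^\varepsilon)$. For $g\in K$ let $\dd_\nn(g)$ be the
largest divisor of $\nn$ modulo which $g$ is scalar. For a number field put
$d=[F:\Q]$.

Let $B$ be the upper triangular Borel subgroup. For $1\le m<n$ let
$P_m=L_mU_m$ be the standard parabolic subgroup with
$L_m=\GL_m\times\GL_{n-m}$, and let $\phi_m$ denote the constant term along
$P_m$ of a function $\phi$ on $[G]$. Right convolution by $f$ is denoted by
$R(f)$. Members of $\FF$ have multiplicity one and generic local components.
Over a function field these components are tempered \cite{Laf}.

\subsection{Conductors}

Let $K_1(\qq)\subset K$ consist of the matrices with last row
$(0,\dots,0,1)$ modulo $\qq$. Its index $\varphi(\qq)$ is the number of
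primitive vectors in $(\Oh/\qq)^n$, so
\begin{equation}\label{eq:phi}
\varphi(\qq)\asymp\abs\qq^n,\qquad
\sum_\qq\varphi(\qq)\abs\qq^{-s}=\zeta_F(s-n)/\zeta_F(s).
\end{equation}
If $\pi_v$ is irreducible and generic with conductor $\pp_v^a$, then by
\cite{JPSS} and \cite{Ree}, whose arguments do not depend on the
characteristic,
\begin{equation}\label{eq:old}
\sum_{j\ge0}\dim\pi_v^{K_1(\pp_v^j)}\,u^j=\frac{u^a}{(1-u)^n}.
\end{equation}
We write $\qq_\pi$ for the conductor ideal of $\pi\in\FF$.

\subsection{Siegel sets}

Put $A_0=A$ for a number field. For a function field fix a place $v_0$ and
put $A_0=\varpi_{v_0}^{\mathbb Z}$. Let $\mathbf K\supset K$ be the standard
maximal compact subgroup of $G(\A)$. By reduction theory there are $c_0>0$
and a compact set $\Omega_B\subset B(\A)$ such that
$\mathfrak S=\Omega_BA^+\mathbf K$ maps onto $[G]$, where
\[
A^+=\{\diag(a_1,\dots,a_n):a_i\in A_0,\ a_n=1,\ \abs{a_i/a_{i+1}}\ge c_0\}.
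\]
Here $\abs\cdot$ is the idele norm. There is a compact set
$\Omega_0\subset G(\A)$ with $\Omega_Ba\mathbf K\subset a\Omega_0$ for all
$a\in A^+$.

For $T\ge2$ let $A^+(T)$ be the part of $A^+$ where all
$\abs{a_i/a_{i+1}}\le T$. Let $\XX_T$ be the image of
$\Omega_BA^+(T)\mathbf K$ in $[G]$. It is compact and right $K$-invariant.
Put $\delta_B(a)=\prod_{i<j}\abs{a_i/a_j}$. Integration on
$AB(F)\backslash G(\A)$ in Iwasawa coordinates gives, for $\Phi\ge0$,
\begin{equation}\label{eq:iwasawa}
\int_{\XX_T}\Phi\ll\int_{A^+(T)}\sup_{y\in\Omega_0}\Phi(ay)\,\frac{da}{\delta_B(a)},
\qquad \vol(\XX_T)=V+O(T^{-1}).
\end{equation}

\begin{lemma}[Nonscalar rational points]\label{lem:points}
Fix a compact set $\Omega\subset\Mat_n(F_\infty)$, to be ignored for a
function field. For ideals $\bb,\dd$ let $\mathcal L_{\bb,\dd}$ be the set
of $g\in\Omega\times\bb^{-1}\Mat_n(\Oh)$ whose finite part is congruent to a
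scalar modulo $\bb^{-1}\dd$. Then
\[
\int_{\XX_T}\#\{\gamma\in G(F)\text{ nonscalar}:x^{-1}\gamma x\in\mathcal L_{\bb,\dd}\}\,dx
\ll\frac{\abs\bb^{n^2}}{\abs\dd}(\log T)^{n-1}.
\]
\end{lemma}

\begin{proof}
A box $\{\xi\in\A:\abs\xi_v\le\abs{t}_v\text{ for all }v\}$ of size $\abs t$
contains $O(\abs t)$ nonzero elements of $F$. Let $x=ay$ with
$y\in\Omega_0$. Conjugation by $y$ fixes scalars and enlarges boxes by a
bounded factor. So if $x^{-1}\gamma x\in\mathcal L_{\bb,\dd}$, the
coordinates
\[
\gamma_{11},\qquad\gamma_{ii}-\gamma_{11}\ \ (i>1),\qquad\gamma_{ij}\ \ (i\ne j)
\]
lie in boxes of sizes $O(\abs\bb)$, $O(\abs\bb/\abs\dd)$ and
$O(\abs{a_i/a_j}\abs\bb/\abs\dd)$. The coordinate in position $(i,j)$ thus
has $O(\abs\bb\max(1,\abs{a_i/a_j}))$ possible values. If $\gamma$ is
nonscalar, some coordinate other than $\gamma_{11}$ is nonzero, and for that
coordinate the bound improves by a factor $\abs\dd$. The integrand is
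therefore $O(\abs\bb^{n^2}\delta_B(a)/\abs\dd)$. Now use \eqref{eq:iwasawa}.
\end{proof}

For a number field put $\abs{\nabla\phi}^2=\sum_i\abs{Y_i\phi}^2$, where
$(Y_i)$ is a fixed real basis of $\Mat_n(F_\infty)$ acting by right
derivation.

\begin{lemma}[Cusp forms at large height]\label{lem:cusp}
Let $\phi\in L^2([G])$ be smooth, cuspidal and right $K(\nn)$-invariant.
\begin{enumerate}
\item Over a function field, $\phi$ is supported in $\XX_T$ for
$T=C\abs\nn$, where $C$ is a constant.
\item Over a number field,
$\norm\phi_{L^2([G]\setminus\XX_T)}\ll\abs\nn\,T^{-1/d}\norm{\nabla\phi}_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of $\XX_T$ is covered by the sets $\mathfrak S_m$ of
$x=ay\in\mathfrak S$ with $\abs{a_m/a_{m+1}}>T$. For such $x$, the function
$u\mapsto\phi(ux)$ on the vector group $U_m(\A)$ is invariant under $U_m(F)$
and under $aU_m(\mathfrak c\nn)a^{-1}$, where the ideal $\mathfrak c$ depends
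only on $\Omega_0$.

Over a function field the latter group is a product of boxes of size
$\gg T/\abs\nn$. By Riemann--Roch, $\A$ is the sum of $F$ and any box of size
greater than $q^{2g_F-2}$. Hence $\phi(x)=\phi_m(x)=0$ if $C$ is large.

Over a number field $a$ is archimedean. With $l=\abs{\mathfrak c\nn}$, the
constant term $\phi_m(x)=0$ is the mean of $\phi(e^Yx)$ over a fundamental
domain for $\mathfrak u_m(l\OO_F)$ in $\mathfrak u_m(F_\infty)$. We may take
$\norm Y\ll l$ on this domain, and then
$\norm{x_\infty^{-1}Yx_\infty}\ll lT^{-1/d}$. Consequently
\[
\abs{\phi(x)}^2\le\mathbb E_Y\abs{\phi(x)-\phi(e^Yx)}^2
\ll l^2T^{-2/d}\,\mathbb E_Y\int_0^1\abs{\nabla\phi(e^{tY}x)}^2\,dt.
\]
Modulo $U_m(F)$, the element $e^{tY}$ lies in a fixed compact subset of
$U_m(\A)$. So a rational translate of $e^{tY}\mathfrak S$ lies in a fixed
larger Siegel set. By the Siegel property, that set, taken modulo $A$,
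covers $[G]$ boundedly many times. Integration over $\mathfrak S_m$ gives~(2).
\end{proof}

\section{A uniform bound over number fields}

In this section and the next, $F$ is a number field.

\begin{theorem}[Uniform upper bound]\label{thm:uniform}
Let $\qq$ be an ideal and $X\ge2$. The number of $\pi\in\FF$ such that
$\qq_\pi\mid\qq$ and $c(\pi_\infty\otimes\abs\det^{it})\le X$ for some real
$t$ is
\[
O\bigl(\abs\qq^nX^n(\log X)^{n(d+1)}\bigr).
\]
\end{theorem}

\subsection{Almost invariant vectors}

\begin{lemma}[Derivatives along rows]\label{lem:vector}
Let $v$ be archimedean and let $\pi$ be an irreducible generic unitary
representation of $G(F_v)$. There are powers of two
$M_1\ge\dots\ge M_n\ge1$ with $\prod_jM_j^{[F_v:\R]}\asymp c(\pi)$, and a
smooth unit vector $f$, such that
\[
\norm{\pi(Y)f}\ll\max_jM_j\norm{Y_j}\qquad(Y\in\Mat_n(F_v)).
\]
Here $Y_j$ is the $j$th row of $Y$. The constants depend only on $n$.
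\end{lemma}

\begin{proof}
By Vogan's classification \cite{Vog}, $\pi$ is unitarily induced from
$\sigma=\sigma_1\otimes\dots\otimes\sigma_k$, in any order. Each $\sigma_i$
is either a unitary discrete series $\rho$ of $\GL_1(F_v)$ or $\GL_2(\R)$,
or a complementary series induced from
$\rho\abs\det^s\otimes\rho\abs\det^{-s}$ with $0<s<1/2$. The gamma
parameters $\mu$ of $\sigma_i$ are within a bounded distance of one another.
Choose a power of two $N_i\ge1$ with $1+\abs\mu\asymp N_i$ for all of them.

The infinitesimal character of $\sigma_i$ has norm $O(N_i)$. By Frobenius
reciprocity, $\sigma_i$ contains a type for the maximal compact subgroup
with highest weight $O(N_i)$. Let $w_i$ be a unit vector of this type. For
an orthonormal basis $(Z_l)$ adapted to the Cartan decomposition,
$-\sum_lZ_l^2$ is a fixed linear combination of the Casimir elements of the
group and of its maximal compact subgroup. It acts on $w_i$ by a scalar
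$O(N_i^2)$. By unitarity this scalar is $\sum_l\norm{\sigma_i(Z_l)w_i}^2$.
Thus
\begin{equation}\label{eq:block}
\norm{\sigma_i(Z)w_i}\ll N_i\norm Z.
\end{equation}

Order the blocks so that $N_1\ge\dots\ge N_k$, and put $M_j=N_i$ when $j$
lies in the $i$th block. Let $P=LU$ be the block upper triangular parabolic
subgroup and $U^-$ the opposite unipotent radical. The norm of the induced
representation is the $L^2$ norm on $U^-$. Fix $\beta\in C_c^\infty(U^-)$
with $\norm\beta_2=1$, put $w=\bigotimes_iw_i$, and define
\[
f(pu)=\delta_P(p)^{1/2}\beta(u)\sigma(p)w\qquad(p\in P,\ u\in U^-),
\]
with $f=0$ off the big cell. This is a smooth unit vector. Write
$uYu^{-1}=Z_++Z_0+Z_-$ in $\mathfrak u\oplus\mathfrak l\oplus\mathfrak u^-$.
Then
\[
(\pi(Y)f)(u)=\beta(u)\,(\delta_P^{1/2}\sigma)(Z_0)w
+\tfrac{d}{dt}\beta(e^{tZ_-}u)\big|_{t=0}\,w.
\]
By linearity we may assume that only one row of $Y$ is nonzero, and that it
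lies in the $i$th block. Since $u$ is block lower triangular, the rows of
$uYu^{-1}$ in the earlier blocks vanish. So $Z_0$ involves only blocks
$i'\ge i$, where $N_{i'}\le N_i$. By \eqref{eq:block} the right side is
$O(N_i\norm Y)$, and it vanishes off the support of $\beta$.
\end{proof}

\subsection{Proof of the bound}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Apply Lemma~\ref{lem:vector} to $\pi_v\otimes\abs\det^{it}$ at each
archimedean place. There are $O((\log X)^{nd})$ possibilities for the
resulting array $(M_{v,j})$. Fix one, and let $\mathcal F$ be the set of
$\pi$ assigned to it. It suffices to prove
$\abs{\mathcal F}\ll\abs\qq^nX^n(\log X)^{n-1}$.

Let $\mathfrak g^1\subset\Mat_n(F_\infty)$ be the Lie algebra of the kernel
of $\abs\det$. It is a complement to the Lie algebra of $A$, and its action
is unaffected by the twist. For a small constant $\tau>0$ put
\[
\mathfrak B=\{Y\in\Mat_n(F_\infty):\norm{Y_{v,j}}\le\tau/M_{v,j}\text{ for all }v,j\}.
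\]
This is a symmetric convex set of bounded diameter and volume $\gg X^{-n}$.
By Brunn's theorem its section by $\mathfrak g^1$ is the largest of the
parallel sections. Hence the image $\mathcal B$ of
$\exp(\mathfrak B\cap\mathfrak g^1)$ in $A\backslash G(F_\infty)$ has volume
$\gg X^{-n}$. Let $h$ be the characteristic function of
$\mathcal B\times K_1(\qq)$, normalized to have integral one.

For $\pi\in\mathcal F$ choose a unit $K_1(\qq)$-fixed cusp form $\phi_\pi$
in $\pi$ whose archimedean components are the vectors of the lemma.
Unitarity gives $\norm{\pi(e^Y)\phi_\pi-\phi_\pi}\le\norm{\pi(Y)\phi_\pi}$,
which is $O(\tau)$ for $Y\in\mathfrak B\cap\mathfrak g^1$. We can therefore
fix $\tau$ so that $\norm{R(h)\phi_\pi-\phi_\pi}_2\le1/4$. Also
$\norm{\nabla\phi_\pi}_2\ll X$. Take $T=C(\abs\qq X)^d$ with $C$ large. Then
Lemma~\ref{lem:cusp} gives $\norm{\phi_\pi}_{L^2(\XX_T)}\ge1/2$, and so
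\[
\norm{R(h)\phi_\pi}_{L^2(\XX_T)}\ge1/4.
\]

The $\phi_\pi$ are orthonormal. Bessel's inequality, applied to the kernel of
$R(h)$, gives
\[
\sum_{\pi\in\mathcal F}\abs{R(h)\phi_\pi(x)}^2
\le\int_{[G]}\Bigl|\sum_{\gamma\in G(F)}h(x^{-1}\gamma y)\Bigr|^2dy
=\sum_{\gamma\in G(F)}(h*h^*)(x^{-1}\gamma x).
\]
We have $0\le h*h^*\le\norm h_\infty\ll\abs\qq^nX^n$. Since
$\abs{\det(x^{-1}\gamma x)}=1$, a nonzero term has
$x^{-1}\gamma x\in\Omega\times K_1(\qq)$ for a fixed compact
$\Omega\subset G(F_\infty)$. Thus
\[
\abs{\mathcal F}\ll\abs\qq^nX^n\,I,\qquad
I=\int_{\XX_T}\#\{\gamma\in G(F):x^{-1}\gamma x\in\Omega\times K_1(\qq)\}\,dx.
\]

The scalar $\gamma$ are units in a compact set, and they contribute $O(1)$
to $I$. For the others, average over right translations by $K$. For $g\in K$,
the probability that $k^{-1}gk\in K_1(\qq)$ is the proportion of primitive
row vectors modulo $\qq$ killed by $g-1$. The kernel of $g-1$ on
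$(\Oh/\qq)^n$ has at most $\abs\qq^{n-1}\abs{\dd_\qq(g)}$ elements. So the
probability is $O(\abs{\dd_\qq(g)}/\abs\qq)$, and Lemma~\ref{lem:points}
yields
\[
I\ll1+\sum_{\dd\mid\qq}\frac{\abs\dd}{\abs\qq}\cdot\frac{(\log T)^{n-1}}{\abs\dd}
\ll1+\frac{(\log(\abs\qq X))^{n-1}}{\abs\qq^{1/2}}\ll(\log X)^{n-1}.\qedhere
\]
\end{proof}

\section{The Weyl--Schanuel law}

Fix a finite set $S$ of places containing the archimedean ones. Let $\Pi_S$
be the tempered dual of $A\backslash G(F_S)$. Let $\zeta^S$ be $\zeta_F$
without its Euler factors in $S$, and put
\[
\kappa_S=\frac{V\Res_{s=1}\zeta^S(s)}{(n+1)\,\zeta^S(n+1)^{n+1}}.
\]
The following is the precise form of Theorem~\ref{thm:A}.

\begin{theorem}[Counting and equidistribution]\label{thm:main}
The function $c^{-n-1}$ is $\mu_S$-integrable. For every Borel set
$\UU\subset\Pi_S$ with $\mu_S(\partial\UU)=0$,
\begin{equation}\label{eq:main}
\lim_{Q\to\infty}Q^{-n-1}\#\{\pi\in\FF(Q):\pi_S\in\UU\}
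=\kappa_S\int_\UU c^{-n-1}\,d\mu_S.
\end{equation}
The number of $\pi\in\FF(Q)$ with $\pi_S$ nontempered is $o(Q^{n+1})$.
\end{theorem}

\subsection{Bounded sets}

A subset of the unitary dual is \emph{bounded} if its members have bounded
infinitesimal characters and have fixed vectors under a common compact open
subgroup at the finite places of $S$. The generic representations with
$c(\pi_S)\le Y$ form a bounded set. Call a bounded set \emph{good} if it is
either disjoint from $\Pi_S$, or contained in $\Pi_S$ with null boundary.

We use the following case of the limit multiplicity theorem. For every good
$\UU$, as $\abs\qq\to\infty$ through ideals prime to $S$,
\begin{equation}\label{eq:LM}
\sum_{\pi\in\FF,\ \pi_S\in\UU}\dim(\pi^S)^{K_1(\qq)}
=\bigl(V\mu_S(\UU)+o(1)\bigr)\varphi(\qq).
\end{equation}
This is \cite[Theorem~1.4]{FL}, whose hypotheses (TWN) and (BD) hold for
$\GL_n$ by \cite[Proposition~5.5 and Theorem~5.15]{FLM}.\footnote{The
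passage from traces to sets in \cite{FL} uses Sauvageot's density principle.
See \cite{Tak} for a repair of its proof.}
The family $K_1(\qq)$ is non-degenerate because its intersections with
$\SL_n$ have volume tending to zero. A scalar $z\ne1$ belongs to only
finitely many of its members, so the limit is $\mu_S$. Residual
representations are nontempered at infinity, so they may be omitted.

\begin{lemma}[The sieve]\label{lem:sieve}
Let $\qq_\pi^S$ be the part of $\qq_\pi$ prime to $S$. For every good $\UU$,
\[
\#\{\pi\in\FF:\pi_S\in\UU,\ \abs{\qq^S_\pi}\le Y\}
=\bigl(\kappa_S\mu_S(\UU)+o(1)\bigr)Y^{n+1}.
\]
\end{lemma}

\begin{proof}
Let $D(Y)$ be the sum of the left side of \eqref{eq:LM} over $\abs\qq\le Y$.
By \eqref{eq:phi} and \eqref{eq:LM}, $Y^{-n-1}D(Y)$ is bounded and tends to
$\kappa_S\mu_S(\UU)\zeta^S(n+1)^n$. Write
$\zeta^S(s)^{-n}=\sum_\dd b(\dd)\abs\dd^{-s}$. By \eqref{eq:old}, the number
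in question is $\sum_\dd b(\dd)D(Y/\abs\dd)$. The Dirichlet series converges
absolutely at $s=n+1$, so dominated convergence applies.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $c$ is continuous on $\Pi_S$, and all but countably many of its
level sets are null. A good subset of $\Pi_S$ can therefore be cut into
finitely many good pieces on each of which $c$ varies by a factor at most
$1+\varepsilon$. Since $c(\pi)=c(\pi_S)\abs{\qq_\pi^S}$, applying
Lemma~\ref{lem:sieve} to the pieces and letting $\varepsilon\to0$ proves
\eqref{eq:main} for bounded $\UU$. The lemma also shows that a bounded
nontempered set contributes $o(Q^{n+1})$.

It remains to bound the tail. Sort $\pi\in\FF(Q)$ by the $S$-part
$\mathfrak a$ of $\qq_\pi$ and by the power of two $X$ with
$X/2\le c(\pi_\infty)<X$. By Theorem~\ref{thm:uniform}, the pair
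$(\mathfrak a,X)$ contributes
\[
\ll\sum_{\abs\qq\le2Q/(\abs{\mathfrak a}X)}(\abs\qq\abs{\mathfrak a}X)^n(\log X)^{n(d+1)}
\ll Q^{n+1}\,\frac{(\log X)^{n(d+1)}}{\abs{\mathfrak a}X}.
\]
The last fraction is summable over ideals $\mathfrak a$ supported in $S$ and
powers of two $X$. Hence $\abs{\FF(Q)}\ll Q^{n+1}$, and
\[
\lim_{Y\to\infty}\ \sup_{Q\ge1}\ Q^{-n-1}\#\{\pi\in\FF(Q):c(\pi_S)>Y\}=0.
\]
The first of these facts and the bounded case show that $c^{-n-1}$ is
integrable. The second reduces the remaining assertions to the bounded case.
\end{proof}

\begin{remark}[Other normalizations]
The proof uses only that the archimedean conductor is continuous on the
tempered dual and is $\gg\min_tc(\pi_\infty\otimes\abs\det^{it})$. So the
theorem also holds for the other usual conventions, including the one in
which the conductor is minimized over twists.
\end{remark}

\section{Cuspidal multiplicities over function fields}\label{sec:mult}

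From now on $F$ is a function field, and $\delta_0=1/(3n^3)$. Let $\sigma$ be
a finite-dimensional representation of $K/K(\nn)$. Put
\[
\mult(\sigma)=\sum_{\pi\in\FF}\dim\Hom_K(\sigma,\pi).
\]
Let $\theta_m(b)=\diag(b^{n-m}1_m,\,b^{-m}1_{n-m})$. This cocharacter is
central in $L_m$ and has determinant one. Let $E(\sigma)$ be the number of
pairs $(m,\eta)$ such that $\eta$ is a character of $\Oh^\times$ occurring,
through $\theta_m$, in the space of $(U_m\cap K)$-fixed vectors of $\sigma$.

\begin{theorem}[Multiplicity of a $K$-type]\label{thm:mult}
There is $\delta_1\in(0,1)$, depending only on $n$, with the following
property. Suppose that $H\ge1$ and
\begin{equation}\label{eq:ratio}
\abs{\tr\sigma(g)}\le H\,\abs{\dd_\nn(g)}\,\abs\nn^{-\delta_0}\dim\sigma\qquad(g\in K).
\end{equation}
Then
\[
\mult(\sigma)=(q-1)V\dim\sigma^{\Fq^\times}
+O\bigl(H(1+E(\sigma))\abs\nn^{-\delta_1}\dim\sigma\bigr).
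\]
\end{theorem}

Let $\HH=(L^2([G])\otimes\sigma^\vee)^K$. Its cuspidal subspace $\HH_0$ has
dimension $\mult(\sigma)$. Take $T=C\abs\nn$ as in Lemma~\ref{lem:cusp}, and
let $J$ be multiplication by the characteristic function of $\XX_T$. This is
an orthogonal projection of finite rank on $\HH$, and it is the identity
on~$\HH_0$.

\subsection{Truncated traces}

\begin{lemma}[The trace of a Hecke operator]\label{lem:trace}
Let $\Sigma$ be a finite set of places prime to $\nn$, and let $\bb$ be an
ideal supported in $\Sigma$. Let $f$ be a spherical Hecke function on
$G(F_\Sigma)$, supported on matrices with entries in $\bb^{-1}$ and with
unit determinant at each place of $\Sigma$. Then
\[
\tr\bigl(JR(f)\bigr)=(q-1)\vol(\XX_T)f(1)\dim\sigma^{\Fq^\times}
+O\bigl(H\norm f_\infty\abs\bb^{n^2}\abs\nn^{-\delta_0/2}\dim\sigma\bigr).
\]
\end{lemma}

\begin{proof}
Put $f_\sigma(g)=f(g_\Sigma)\overline{\tr\sigma(g^\Sigma)}$ if $g^\Sigma\in K$,
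and $f_\sigma(g)=0$ otherwise. The trace is
\[
\int_{\XX_T}\sum_{\gamma\in G(F)}f_\sigma(x^{-1}\gamma x)\,dx.
\]
The kernel also involves a sum over $A$, but on the diagonal only the
identity of $A$ contributes, by the degree of the determinant. A scalar
$\gamma$ contributes only if it lies in $\Fq^\times$, and these scalars give
the main term. By \eqref{eq:ratio} and Lemma~\ref{lem:points}, the other
terms contribute
\[
\ll H\norm f_\infty\dim\sigma\sum_{\dd\mid\nn}
\frac{\abs\dd}{\abs\nn^{\delta_0}}\cdot\frac{\abs\bb^{n^2}}{\abs\dd}(\log T)^{n-1}.\qedhere
\]
\end{proof}

\subsection{Annihilating constant terms}

For a character $\eta$ of the compact group $F^\times\backslash\A^1$ and
$\phi\in\HH$, put
\[
\phi_{m,\eta}(x)=\int_{F^\times\backslash\A^1}\phi_m(\theta_m(b)x)\,\overline{\eta(b)}\,db.
\]
The subspace $\HH_{m,\eta}=\{\phi:\phi_{m,\eta}=0\}$ is closed, and $\HH_0$
is the intersection of all these subspaces. Let $\mathcal E$ be the set of
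pairs with $\HH_{m,\eta}\ne\HH$. We claim that
\begin{equation}\label{eq:E}
\abs{\mathcal E}\le h_FE(\sigma).
\end{equation}
Indeed, by the Iwasawa decomposition a nonzero $\phi_{m,\eta}$ is nonzero at
some point of $L_m(\A)$. Its value there is a $(U_m\cap K)$-fixed vector of
$\sigma^\vee$ on which $\theta_m(\Oh^\times)$ acts by $\eta^{-1}$. So
$\eta|_{\Oh^\times}$ is counted by $E(\sigma)$. Each character of
$\Oh^\times$ has at most $h_F$ extensions to $F^\times\backslash\A^1$.

\begin{lemma}[A Hecke operator at two places]\label{lem:kill}
Let $v\ne w$ be places of the same degree, prime to $\nn$. For every pair
$(m,\eta)$ there is a self-adjoint spherical Hecke function $f$ on
$G(F_v)\times G(F_w)$ such that
\begin{enumerate}
\item $R(f)\HH\subset\HH_{m,\eta}$;
\item $f(1)=1$, and the Satake transform $\hat f$ is $O(1)$ on the tempered
spectrum;
\item $f$ is supported on matrices with unit determinant at $v$ and $w$ and
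entries in $(\pp_v\pp_w)^{-C_1}$, where $C_1\ge1$ depends only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The idele $b=\varpi_v\varpi_w^{-1}$ has norm one. Put $z=\eta(b)$. Let $t$
and $t'$ be the Satake parameters at $v$ and $w$, and set
\[
p_z(t,t')=\prod_{\theta,\theta'}\bigl(t^\theta(t')^{-\theta'}-z\bigr),
\]
where $\theta$ and $\theta'$ run over the Weyl orbit of $\theta_m$. This is a
nonzero Laurent polynomial, symmetric and homogeneous of degree zero in each
set of variables. Define $f$ by requiring that, on the compact torus,
\[
\hat f=\abs{p_z}^2\Big/\int\abs{p_z}^2\,d\mu_v\,d\mu_w.
\]
By Macdonald's formula, the unramified Plancherel measure is comparable to
$\prod_{i<j}\abs{t_i-t_j}^2dt$, with constants depending only on $n$. Since
$z$ lies on the unit circle, compactness bounds the denominator from below.
This gives (2). The Satake transform is triangular for the dominance order,
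which gives (3).

Right convolution commutes with $\phi\mapsto\phi_{m,\eta}$. Consider
$\delta_{P_m}^{-1/2}\phi_{m,\eta}$ as a function on
$L_m(F_v)\times L_m(F_w)$, with the other variables fixed. On it $R(f)$ acts
through the spherical Hecke function of $L_m$ with the same Satake transform
$\hat f$. In the spherical algebra of $L_m$, this element is a multiple of
$t^{\theta_m}(t')^{-\theta_m}-z$. The monomial acts as translation by the
central element $\theta_m(b)$. Since $\delta_{P_m}(\theta_m(b))=1$, it acts
by $\eta(b)=z$. This proves (1).
\end{proof}

\subsection{Averaging over pairs of places}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Lemma~\ref{lem:trace} with $\Sigma=\emptyset$, together with
\eqref{eq:iwasawa}, gives
\begin{equation}\label{eq:upper}
\mult(\sigma)\le\tr J=(q-1)V\dim\sigma^{\Fq^\times}
+O\bigl(H\abs\nn^{-\delta_0/2}\dim\sigma\bigr).
\end{equation}
This proves the theorem when $\abs\nn$ is bounded, so assume that it is
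large. Put $\epsilon=\delta_0/(16C_1n^2)$ and
$l=\lfloor\epsilon\deg\nn\rfloor$. There are $\gg q^l/l$ places of degree
$l$, and $O(1)$ of them divide $\nn$. We can therefore choose $k\ge q^{l/2}$
disjoint pairs of places of degree $l$ prime to $\nn$.

For $e\in\mathcal E$ let $f_{e,1},\dots,f_{e,k}$ be the functions that
Lemma~\ref{lem:kill} attaches to these pairs, and put
$T_e=k^{-1}\sum_iR(f_{e,i})$. The $T_e$ are commuting bounded self-adjoint
operators. Let $N_e$ be the orthogonal projection onto $\ker T_e$. The image
of $1-N_e$ is the closure of the image of $T_e$, so it lies in $\HH_e$.
Hence the orthogonal projection $P_0$ onto $\HH_0$ satisfies
\[
P_0\ge\prod_e(1-N_e)\ge1-\sum_eN_e\ge1-\sum_e(1-T_e)^2.
\]
It follows that
\begin{equation}\label{eq:lower}
\mult(\sigma)=\tr(JP_0J)\ge\tr J-\sum_{e\in\mathcal E}\tr\bigl(J(1-T_e)^2\bigr).
\end{equation}

Now $(1-T_e)^2=k^{-2}\sum_{i,j}R(f_{ij})$, where
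$f_{ij}=(1-f_{e,i})*(1-f_{e,j})$ and $1$ is the unit of the Hecke algebra.
The Satake transform of $f_{ij}$ is bounded on the tempered spectrum, so
$\norm{f_{ij}}_\infty\ll1$ by Plancherel inversion. If $i\ne j$, the two
factors live at different places and each vanishes at the identity. Thus
$f_{ij}(1)=0$. Lemma~\ref{lem:trace} applies to each $f_{ij}$ with
$\abs\bb\le q^{4C_1l}$, so that $\abs\bb^{n^2}\le\abs\nn^{\delta_0/4}$. It
gives
\[
\tr\bigl(J(1-T_e)^2\bigr)\ll\bigl(k^{-1}+H\abs\nn^{-\delta_0/4}\bigr)\dim\sigma.
\]
Together with \eqref{eq:E}, \eqref{eq:upper} and \eqref{eq:lower}, this
proves the theorem with $\delta_1=\epsilon/2$.
\end{proof}

\section{Local estimates}

In this section we fix a place $v$ and write $\OO,\pp,\varpi$ for
$\OO_v,\pp_v,\varpi_v$. All constants depend only on $n$. Put
$K_v(\ell)=1+\pp^\ell\Mat_n(\OO)$ for $\ell\ge1$, and $K_v(0)=K_v$. For
$g\in K_v$ let $j(g)$ be the supremum of the $j$ such that $g$ is scalar
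modulo $\pp^j$.

\subsection{Cells and character ratios}

Fix an additive character $\psi$ of $F_v$ that is trivial on $\OO$ but not
on $\pp^{-1}$. For $1\le r\le\ell/2$, the characters of
$K_v(\ell-r)/K_v(\ell)$ are
\begin{equation}\label{eq:cell}
\chi_\xi(k)=\psi\bigl(\varpi^{-\ell}\tr(\xi(k-1))\bigr),\qquad\xi\in\Mat_n(\OO/\pp^r).
\end{equation}
The classes $\xi$ are the \emph{cells} of \cite{LS}. The \emph{level} of an
irreducible representation $\sigma$ of $K_v$ will mean the least $\ell\ge0$
such that some twist $\sigma\otimes(\chi\circ\det)$ is trivial on $K_v(\ell)$.

\begin{lemma}[Character ratios]\label{lem:ratio}
If $\sigma$ is irreducible of level $\ell$, then
\[
\abs{\tr\sigma(g)}\ll q_v^{\min(j(g),\ell)-\delta_0\ell}\dim\sigma\quad(g\in K_v),
\qquad\dim\sigma\gg q_v^{\delta_0\ell}.
\]
\end{lemma}

\begin{proof}
The set $\{g:j(g)\ge j\}$ has volume $O(q_v^{-3j})$. So the second assertion
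follows from the first and the identity $\int_{K_v}\abs{\tr\sigma}^2=1$. For
the first we may assume that $\sigma$ is trivial on $K_v(\ell)$ and that
$j=j(g)<\ell/3$, since otherwise the bound is trivial.

Suppose that $\ell=1$. We may assume that $q_v$ is large. Gluck \cite{Glu}
proved that every nontrivial irreducible character $\chi$ of
$\SL_n(\OO/\pp)$ satisfies $\abs{\chi(x)}\ll q_v^{-1/2}\chi(1)$ for
noncentral $x$. The restriction of $\sigma$ to this group has no trivial
constituent. Since $g$ has at least $q_v$ conjugates modulo $\pp$, the
commutator $[g,k]$ is central modulo $\pp$ with probability at most $n/q_v$.
The identity
$\abs{\tr\sigma(g)}^2=\dim\sigma\int_{K_v}\tr\sigma([g,k])\,dk$ now gives
$\abs{\tr\sigma(g)}\ll q_v^{-1/4}\dim\sigma$.

Suppose that $\ell\ge2$, and put $r=\lfloor\ell/2\rfloor\ge\ell/3$. The cells
occurring in $\sigma$ form one $K_v$-orbit and have equal multiplicities.
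Let $\xi$ be one of them. It is nonscalar modulo $\pp$, for otherwise
$K_v(\ell-1)$ would act through the determinant and a twist would lower the
level. The operator $\sigma(g)$ permutes the isotypic spaces. Hence
$\abs{\tr\sigma(g)}/\dim\sigma$ is at most the probability that
$k\xi k^{-1}$ commutes with $g$ modulo $\pp^r$. Write $g=z+\varpi^jg_1$ with
$z$ scalar and $g_1$ nonscalar modulo $\pp$. The condition becomes
\[
[k\,\xi\operatorname{adj}(k),\,g_1]\equiv0\pmod{\pp^{r-j}},
\]
where $\operatorname{adj}$ is the adjugate matrix.

Some entry of the left side is a polynomial in $k$ that is nonzero modulo
$\pp$. To see this, work over the algebraic closure of the residue field.
Some conjugate of $\xi$ has a nonzero off-diagonal entry. Decomposing under
the diagonal torus and then permuting coordinates, we find that the span of
the conjugates of $\xi$ contains every matrix unit $E_{ab}$ with $a\ne b$.
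Only scalars commute with all of these. Since $K_v$ has measure at least
$1/4$ in $\Mat_n(\OO)$, Lemma~\ref{lem:sublevel} bounds the probability by
$4n^3q_v^{-(r-j)/n^3}\le4n^3q_v^{j-\delta_0\ell}$.
\end{proof}

\subsection{Typical representations}

An irreducible representation $\sigma$ of $K_v$ is \emph{typical} if all
irreducible representations of $G(F_v)$ containing it have the same inertial
supercuspidal support. The trivial representation is typical, and twists of
typical representations are typical.

\begin{lemma}[Few characters on the Levi center]\label{lem:few}
If $\sigma$ is typical, at most $2^n$ characters of $\theta_m(\OO^\times)$
occur in its $(U_m\cap K_v)$-fixed vectors.
\end{lemma}

\begin{proof}
Let $\rho$ be an irreducible representation of $L_m\cap K_v$ occurring in
that space. Choose an irreducible representation $\tau_1\otimes\tau_2$ of
$L_m(F_v)$ containing $\rho$, for instance a quotient of the compact
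induction of $\rho$. By Frobenius reciprocity, its parabolic induction
contains $\sigma$. So the inertial support of $\tau_1$ is a submultiset of
the support determined by $\sigma$, and that of $\tau_2$ is the complement.
There are at most $2^n$ choices. Each determines the central characters of
$\tau_1$ and $\tau_2$ on $\OO^\times$.
\end{proof}

We recall the tempered types of Schneider and Zink \cite{SZ}, which are
built from the types of Bushnell and Kutzko \cite{BK}. The multiplicities are
written out in \cite[\S6]{Sho}. The construction is independent of the
characteristic.

Consider an inertial support whose inertially distinct factors have
multiplicities $e_1,\dots,e_k$. The components $\Theta_\nu$ of the tempered
dual with this support are indexed by tuples $\nu=(\nu_i)$, where $\nu_i$ is
the partition of $e_i$ into lengths of segments. There are typical
representations $\sigma_\lambda$ for this support, indexed by the same
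tuples, such that
\begin{equation}\label{eq:SZ}
\dim\Hom_{K_v}(\sigma_\lambda,\pi)=\prod_i\mathsf K_{\lambda_i\nu_i}\quad(\pi\in\Theta_\nu),
\qquad
\dim\sigma_\lambda=D\prod_iu_{\lambda_i}(q_i).
\end{equation}
Here $\mathsf K$ is the Kostka matrix, which is unitriangular for the
dominance order. The integer $D\ge1$ and the powers $q_i$ of $q_v$ depend
only on the support. For a partition $\alpha$ of $e$, the generic degree
$u_\alpha$ is a monic polynomial of degree $\binom e2-\sum_j(j-1)\alpha_j$.
This degree is zero for $\alpha=(1^e)$ and increases strictly along the
dominance order.

\begin{lemma}[Isolating a component]\label{lem:isolate}
On the tempered dual, the characteristic function of $\Theta_\nu$ is
\[
\pi\longmapsto\sum_{\lambda\le\nu}c_\lambda\dim\Hom_{K_v}(\sigma_\lambda,\pi),
\qquad c_\nu=1,\quad\sum_\lambda\abs{c_\lambda}\ll1.
\]
We have $\mu_v(\Theta_\nu)=\sum_\lambda c_\lambda\dim\sigma_\lambda$, and
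$\dim\sigma_\lambda\ll\mu_v(\Theta_\nu)$ for $\lambda\le\nu$. If $\nu$ is not
minimal, then $\mu_v(\Theta_\nu)\gg q_v$.
\end{lemma}

\begin{proof}
The first assertion follows by inverting the Kostka matrices. By the
Plancherel formula, the multiplicity of $\sigma_\lambda$ integrates to
$\dim\sigma_\lambda$. Hence $\mu_v(\Theta_\nu)=D\prod_iw_{\nu_i}(q_i)$, where
$w_\alpha$ is a monic polynomial of the same degree as $u_\alpha$. The mass
is positive, so $q_i$ is not a root of $w_{\nu_i}$. Only finitely many
polynomials occur, and each satisfies $\abs{w(x)}\gg x^{\deg w}$ at the
positive integers that are not roots. Comparing with \eqref{eq:SZ} gives the
remaining assertions.
\end{proof}

\subsection{Primitive vectors}

Let $a\ge1$ and let $\omega$ be a character of $(\OO/\pp^a)^\times$. Let
$\sigma_\omega$ be the representation of $K_v$ on functions $\Phi$ of
primitive row vectors modulo $\pp^a$ that satisfy $\Phi(zx)=\omega(z)\Phi(x)$.

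\begin{lemma}[The newvector representation]\label{lem:new}
We have
$\abs{\tr\sigma_\omega(g)}\ll q_v^{\min(j(g),a)-\delta_0a}\dim\sigma_\omega$.
At most $2q_v^{\lfloor a/2\rfloor}$ characters of $\theta_m(\OO^\times)$
occur in the $(U_m\cap K_v)$-fixed vectors of $\sigma_\omega$.
\end{lemma}

\begin{proof}
We may assume that $j=j(g)<a$, and write $g=z+\varpi^jg_1$ as before. The
character ratio is at most the proportion of lines fixed by $g$. A generator
$x$ of such a line satisfies $x\wedge xg_1\equiv0$ modulo $\pp^{a-j}$. Some
coordinate of $x\wedge xg_1$ is a quadratic form that is nonzero modulo
$\pp$. So the proportion is $O(q_v^{-(a-j)/2n})$ by Lemma~\ref{lem:sublevel}.

Split vectors as $(x,y)$ according to $L_m$. Let $\Phi\ne0$ be a
$(U_m\cap K_v)$-fixed function that transforms by characters $\eta_1$ and
$\eta_2$ under scaling of $x$ and of $y$. Then $\eta_1\eta_2=\omega$. Choose
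$(x,y)$ in the support of $\Phi$, and let $i\in[0,a]$ be the valuation of
$x$. Units congruent to $1$ modulo $\pp^{a-i}$ fix $x$, so $\eta_1$ has
conductor exponent at most $a-i$. Invariance under $U_m\cap K_v$ allows $y$
to be changed by any vector divisible by $\pp^i$, so $\eta_2$ has conductor
exponent at most $i$. Thus one of the two characters has exponent at most
$\lfloor a/2\rfloor$, and it determines the other.
\end{proof}

\section{Counting over function fields}

\subsection{Counting by conductor}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $\mult(\qq)=\sum_{\pi\in\FF}\dim\pi^{K_1(\qq)}$. The permutation
representation on primitive vectors modulo $\qq$ is the direct sum, over the
characters $\omega$ of $(\Oh/\qq)^\times$, of the representations
$\bigotimes_{v\mid\qq}\sigma_{\omega_v}$. Let $\mathfrak r^2$ be the largest
square dividing $\qq$. By Lemma~\ref{lem:new}, Theorem~\ref{thm:mult} applies
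to each summand with $\nn=\qq$, $H=C^{s(\qq)}$ and
$E\le n2^{s(\qq)}\abs{\mathfrak r}$. For $\qq\ne(1)$ the group $\Fq^\times$
acts freely on primitive vectors. Summing over $\omega$ therefore gives
\[
\mult(\qq)=V\varphi(\qq)+O\bigl(\abs{\mathfrak r}\abs\qq^{n-\delta_1/2}\bigr).
\]
Moreover,
\[
\sum_{\deg\qq=N}\abs{\mathfrak r}\ll q^N\sum_{\deg\mathfrak r\le N}\abs{\mathfrak r}^{-1}\ll(N+1)q^N.
\]

Write $Z(q^{-s})=\zeta_F(s)$. By \eqref{eq:phi} and \eqref{eq:old},
\[
\sum_{\pi\in\FF}u^{\deg\qq_\pi}
=Z(u)^{-n}\sum_\qq\mult(\qq)u^{\deg\qq}
=V\frac{Z(q^nu)}{Z(u)^{n+1}}+W(u),
\]
where $W$ is holomorphic for $\abs u<q^{-n-1+\delta_1/2}$. In this disc the
first term has only a simple pole, at $u=q^{-n-1}$. By Riemann--Roch,
$(1-qu)Z(u)$ takes the value $h_Fq^{1-g_F}/(q-1)$ at $u=1/q$. Cauchy's
estimate completes the proof.
\end{proof}

\subsection{Prescribed ramification}

\begin{proposition}[Typical multiplicities]\label{prop:typical}
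Let $\sigma=\bigotimes_v\sigma_v$, where every $\sigma_v$ is typical and
almost all are trivial. Then, with $\delta_2=\delta_1/(2n^2)$,
\[
\mult(\sigma)=(q-1)V\dim\sigma^{\Fq^\times}+O\bigl((\dim\sigma)^{1-\delta_2}\bigr).
\]
\end{proposition}

\begin{proof}
Let $\ell_v$ be the level of $\sigma_v$. Choose characters $\chi_v$ of
$\OO_v^\times$, almost all trivial, whose twists realize these levels.
Multiply $\chi_{v_0}$ by a character of $(\OO_{v_0}/\pp_{v_0})^\times$ so that
$\prod_v\chi_v$ is trivial on $\Fq^\times=\Oh^\times\cap AF^\times$. This
product then extends to a character $\chi$ of $AF^\times\backslash\A^\times$.
Twisting by $\chi\circ\det$ changes neither side of the formula. So we may
assume that $\sigma$ is trivial on $K(\nn)$, where
$\nn=\pp_{v_0}\prod_v\pp_v^{\ell_v}$.

Lemma~\ref{lem:ratio} gives \eqref{eq:ratio} with $H\ll C^{s(\nn)}$, and
Lemma~\ref{lem:few} gives $E(\sigma)\le n2^{ns(\nn)}$. The error in
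Theorem~\ref{thm:mult} is therefore $O(\abs\nn^{-\delta_1/2}\dim\sigma)$.
Finally, $\dim\sigma\le\abs\nn^{n^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The local components of members of $\FF$ are tempered. Multiply the
expansions of Lemma~\ref{lem:isolate}, using the trivial representation
wherever $\Theta_v$ is unramified. The number to be computed becomes a finite
sum $\sum_\sigma c_\sigma\mult(\sigma)$, with each $\sigma$ as in
Proposition~\ref{prop:typical} and $\sum_\sigma c_\sigma\dim\sigma=\mu(\Theta)$.
Each $\sigma$ has central character $\prod_v\omega_v$, so $\Fq^\times$ acts
trivially. This gives the main term.

Let $\Sigma$ be the set of places where the tuple of partitions is not
minimal. Outside $\Sigma$ the local expansion has one term, with coefficient
one and dimension $\mu_v(\Theta_v)\ge1$. By Lemma~\ref{lem:isolate},
\[
\sum_\sigma\abs{c_\sigma}(\dim\sigma)^{1-\delta_2}\le C^{\abs\Sigma}\mu(\Theta)^{1-\delta_2},
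\qquad
\mu(\Theta)\ge\prod_{v\in\Sigma}\frac{q_v}C.
\]
The second inequality implies
$C^{\abs\Sigma}\ll_\varepsilon\mu(\Theta)^\varepsilon$, which proves the
asymptotic formula.

A coherent datum that does not occur thus has bounded mass. Let $\ell_v$ be
the level of the type $\sigma_\nu$ attached to $\Theta_v$. If $\ell_v=0$,
then $\Theta_v$ is a twist of the unramified component and has mass one. In
general, Lemmas~\ref{lem:ratio} and~\ref{lem:isolate} give
\begin{equation}\label{eq:masslevel}
\mu_v(\Theta_v)\gg q_v^{\delta_0\ell_v}.
\end{equation}
So $\prod_vq_v^{\ell_v}$ is bounded. A twist of $\Theta_v$ has
$K_v(\ell_v)$-fixed vectors, and only finitely many components do. This
proves the last assertion.
\end{proof}

\subsection{Levi densities of cusp forms}

\begin{corollary}[A global form of the Plancherel limit]\label{cor:levi}
Fix a place $v$ and a partition $n=n_1+\dots+n_k$. Choose $\pi\in\FF$,
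unramified outside $v$, with probability proportional to
$\dim\pi_v^{K_v(\ell)}$. Consider the event that the supercuspidal and
discrete series supports of $\pi_v$ both have Levi subgroup
$\prod_i\GL_{n_i}$. As $\ell\to\infty$, its probability tends to the
probability that the characteristic polynomial of a Haar-random element of
$\Mat_n(\OO_v)$ has irreducible factors of degrees $n_1,\dots,n_k$.
\end{corollary}

\begin{proof}
Let $K'=\Fq^\times K_v(\ell)$, and let $\mathbb P_\ell$ be the probability
measure $\vol(K')\dim\tau^{K'}d\mu_v(\tau)$. Let $\Theta(\tau)$ be the
component of $\tau$. The function $\dim\tau^{K'}$ is constant on components.
So for a union $\UU$ of components, Theorem~\ref{thm:C} shows that the
weighted number of $\pi$ with $\pi_v\in\UU$ is
\begin{equation}\label{eq:weighted}
V[K_v:K_v(\ell)]\int_\UU\bigl(1+O(\mu_v(\Theta(\tau))^{-\delta})\bigr)\,d\mathbb P_\ell(\tau).
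\end{equation}

Extend the characters \eqref{eq:cell} trivially to $\Fq^\times K_v(\ell-r)$.
By the Plancherel formula, $\mathbb P_\ell$ is the average over the cells
$\xi$ of probability measures carried by representations containing
$\chi_\xi$. We use \cite[Propositions~4.1 and~6.4, Example~2.6]{LS}: for a
suitable $r=\ell/2+O(1)$ and all but a proportion $O(q_v^{-\ell/4})$ of the
cells, both Levi classes of every tempered representation containing
$\chi_\xi$ equal the factorization type of any lift of $\xi$. Hence the
$\mathbb P_\ell$-probability of our event has the stated limit.

It remains to show that the error in \eqref{eq:weighted} integrates to
$o(1)$. By \eqref{eq:masslevel} it suffices to fix $\ell_0$ and prove that the
set of $\tau$ containing a character $\chi\circ\det$ of $K_v(\ell_0)$ has
mass $o(1)$. Suppose that such a $\tau$ contains $\chi_\xi$ and that
$\ell-r\ge\ell_0$. Then $\chi_\xi$ and $\chi\circ\det$ agree on
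$K_v(\ell-r)\cap gK_v(\ell-r)g^{-1}$ for some $g\in G(F_v)$. By the Cartan
decomposition, this group contains a $K_v$-conjugate of $B\cap K_v(\ell-r)$.
Testing on the elements of determinant one shows that $\xi$ is conjugate
modulo $\pp_v^r$ to a triangular matrix with constant diagonal. The
discriminant of its characteristic polynomial then vanishes modulo $\pp_v^r$.
By Lemma~\ref{lem:sublevel}, the proportion of such cells tends to zero.
\end{proof}

\appendix

\section{A uniform sublevel estimate}

Let $\OO$ be the ring of integers of a non-archimedean local field, with
maximal ideal $\pp$, normalized absolute value and probability Haar measure.
The following standard estimate has a weaker exponent than
\cite[Lemma~A.4]{LS}, but its constant is independent of the polynomial and
of the field.

\begin{lemma}[Uniform sublevel estimate]\label{lem:sublevel}
Let $P\in\OO[x_1,\dots,x_m]$ be nonzero modulo $\pp$, of degree at most
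$D\ge1$ in each variable. For $0<\epsilon<1$,
\[
\vol\{x\in\OO^m:\abs{P(x)}\le\epsilon\}\le mD\,\epsilon^{1/(mD)}.
\]
\end{lemma}

\begin{proof}
Let $m=1$. By Gauss's lemma, $\abs{P(x)}=\prod_\alpha\abs{x-\alpha}$ on
$\OO$, where $\alpha$ runs over the integral roots of $P$ in an algebraic
closure. So $\abs{P(x)}\le\epsilon$ forces $\abs{x-\alpha}\le\epsilon^{1/D}$
for one of at most $D$ roots. Each such condition defines a set of measure at
most $\epsilon^{1/D}$.

For $m>1$, regard $P$ as a polynomial in $x_m$ and choose a coefficient
$P_0(x_1,\dots,x_{m-1})$ that is nonzero modulo $\pp$. By induction, the set
where $\abs{P_0}\le\epsilon^{(m-1)/m}$ has measure at most
$(m-1)D\epsilon^{1/(mD)}$. Off this set, divide $P$ by its largest
coefficient and apply the case of one variable with $\epsilon^{1/m}$. Adding
the two bounds proves the lemma.
\end{proof}

\end{document}
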